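# The Ooguri–Vafa metric is the local model of the Hitchin metric at nodal spectral curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tulli identified the Ooguri–Vafa space with a set of framed wild harmonic bundles, and left open its relation to the hyperkähler metric of the Hitchin moduli space. We determine that relation, in every rank and every genus at least two. Near an integral nodal spectral curve with generic branching, the Hitchin metric differs from an explicit generalized Ooguri–Vafa metric by $O(e^{-cR})$ in every $C^l$ norm, where $R$ is the scale of the Higgs field. The estimate is uniform over a fixed neighbourhood in the Hitchin base, singular fibres included. It follows that the Hitchin metric develops Taub–NUT bubbles and has unbounded curvature.

## 1. Introduction

### 1.1. Previous results

Gaiotto, Moore and Neitzke predicted that the Hitchin metric is asymptotically semiflat away from the singular fibres, and is modelled on the Ooguri–Vafa metric near the generic singular fibres ([GMN], [Ne, §7]). The first prediction is a theorem, by work of Mazzeo–Swoboda–Weiss–Witt [MSWW], Dumas–Neitzke [DN], Fredrickson [Fr] and Mochizuki [M2]. The best results I know towards the second are the following.

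* Tulli [Tu] constructed a bijection between the Ooguri–Vafa space and a set of rank two framed wild harmonic bundles on $\mathbb{CP}^1$, matching twistor coordinates with Stokes data. The metric is transported along this bijection. Its relation to the Hitchin metric is explicitly left open.
* Nackan [Na] identified the holomorphic symplectic forms on Tulli's space with regularized Atiyah–Bott forms.
* Fredrickson–Zimet [FZ] constructed the higher-dimensional Ooguri–Vafa models. Lu [Lu] studied Ooguri–Vafa local models within the Gaiotto–Moore–Neitzke construction in a four-dimensional example.
* He–Horn–Li [HHL] proved semiflat asymptotics for the restriction of the $\mathrm{SL}_2$ Hitchin metric to certain subvarieties lying over the discriminant. Huang–Wang–Xu [HWX] described the special Kähler metric of the base near the discriminant.

We prove the second prediction for the $L^2$ metric itself, on a full neighbourhood of the singular fibre. Tulli's theorem is one of the inputs.

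### 1.2. Setting

Let $X$ be a compact Riemann surface of genus $g\ge2$, with a fixed square root of $K_X$. Let $\mathcal M$ be the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $n\ge2$ and degree $0$. Let $H:\mathcal M\to\mathcal B$ be the Hitchin map, and put $G=\dim\mathcal B=n^2(g-1)+1$.

Let $\omega_1$ be the Kähler form of the Hitchin metric. We normalize it as the reduction of $i\partial\bar\partial(\|A^{0,1}\|^2+\|\Phi\|^2)$, where $\|\Phi\|^2=i\int_X\operatorname{tr}\Phi\wedge\Phi^*$. Let $\omega_R$ be its pullback under $\Phi\mapsto R\Phi$, and let $h_R$ be a harmonic metric for $(E,R\Phi)$.

Fix a spectral curve $\Sigma_0$ satisfying the following condition.

> **(N)** $\Sigma_0$ is integral, its only singularities are $k$ nodes, and every fibre of $\Sigma_0\to X$ has at least $n-1$ points.

For $n=2$, this says that the discriminant is not a square and has only simple and double zeros. Examples with $k=1$ exist on every $X$: take a general section of $K_X^2(-2w)$, with $w$ a Weierstrass point.

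Throughout, the index $j$ runs over $1,\dots,k$. Let $p:\Sigma\to X$ be a nearby smooth spectral curve, with tautological form $\lambda$. Choose a symplectic basis $(A_i,B_i)_{i\le G}$ in which the $A_j$ are the vanishing cycles, $B_j$ crosses the $j$-th neck once, and no other cycle crosses a neck.

The periods $a_i=\oint_{A_i}\lambda$ are holomorphic coordinates on $\mathcal B$ near $\Sigma_0$. Indeed, the tangent space there is the space of sections of the dualizing sheaf of $\Sigma_0$, and such a section is determined by its $A$-periods. Let $B$ be a small polydisc in these coordinates, centred at the point $a^0$ corresponding to $\Sigma_0$. Put
$$\mathcal M^*=H^{-1}\big(B\cap\{a_1\cdots a_k\ne0\}\big).$$

The period matrix $\tau_{il}=\partial_{a_l}\oint_{B_i}\lambda$ equals $\frac1{2\pi i}\operatorname{diag}(\log a_j)$ plus a holomorphic matrix [Fa, Ch. III]. Here diagonal matrices indexed by $j$ are padded with zeros. Put
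$$Y=\operatorname{Im}\tau,\qquad \mathcal K=i\int_\Sigma\lambda\wedge\bar\lambda=2\operatorname{Im}\sum_i\bar a_i\oint_{B_i}\lambda .$$
Then $\mathcal K_{a\bar a}=2Y$, and
$$Y=Y^\circ-\frac1{2\pi}\operatorname{diag}(\log|a_j|),\qquad \mathcal K=\mathcal K^\circ-\frac1\pi\sum_j|a_j|^2\log|a_j|,\tag{1}$$
with $Y^\circ,\mathcal K^\circ$ real analytic near $\overline B$. The block of $Y^\circ(a^0)$ with indices $>k$ is positive definite, since it comes from the period matrix of the normalization of $\Sigma_0$.

A point of $\mathcal M^*$ has $E=p_*(N\otimes p^*K_X^{(n-1)/2})$ with $N\in\operatorname{Jac}(\Sigma)$. Give $N$ a holomorphic connection with trivial $A$-holonomy, and write its $B_i$-holonomy as $e^{2\pi i\xi_i}$. This defines the usual coordinate $\xi\in\mathbb C^G/(\mathbb Z^G+\tau\mathbb Z^G)$. Put $s=\operatorname{Im}\xi$.

### 1.3. The model and the theorem

With $K_0$ the modified Bessel function, define
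$$f(M,x)=-\frac2\pi\sum_{l\ge1}\frac{(-1)^l}{l^2}\cos(2\pi lx)\,K_0(2\pi lM).$$
Put $b_i=Ra_i/\pi$ and $M_j=|b_j|$. For $x\in\mathbb R^G$, set
$$F(a,x)=4\pi^2\,x\cdot Yx-R^2\mathcal K+\sum_jf(M_j,x_j),$$
$$\psi_R^{\rm ov}(a,\xi)=\max_{x}\big(8\pi^2\,x\cdot s-F(a,x)\big),\qquad \omega_R^{\rm ov}=i\partial\bar\partial\psi^{\rm ov}_R.\tag{2}$$
By Lemma 4, the maximum is attained at a unique point $x^*$. Replacing $\xi$ by $\xi+\tau\nu$, with $\nu\in\mathbb Z^G$, replaces $x^*$ by $x^*+\nu$ and adds a pluriharmonic function to $\psi_R^{\rm ov}$. So $\omega_R^{\rm ov}$ is defined on $\mathcal M^*$. Omitting $f$ gives the semiflat potential $\psi_R^{\rm sf}=R^2\mathcal K+4\pi^2s\cdot Y^{-1}s$ and the semiflat form $\omega_R^{\rm sf}$.

Formula (2) is the Legendre transform description [HKLR] of the Gibbons–Hawking metric with coordinates $(b_i,x_i^*)$ and potential matrix
$$V=\frac{F_{xx}}{8\pi^2}=Y+\operatorname{diag}\Big(\frac1{2\pi}\sum_{l\ne0}e^{il\vartheta_j}K_0(2\pi|lb_j|)\Big),\qquad \vartheta_j=\pi-2\pi x_j .$$
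This is the generalized Ooguri–Vafa metric of [GMN, §4.7]. With one variable and $\tau=\frac1{2\pi i}\log a+\text{const}$, it is the four-dimensional metric studied in [Tu].

**Theorem 1.** *Assume (N). After shrinking $B$, there are positive constants $c,R_0,C_0,C_1,\dots$ such that the following hold for all $R\ge R_0$.*

**(a)** *The form $\omega_R^{\rm ov}$ extends to a smooth Kähler form on all of $H^{-1}(B)$.*

**(b)** *There is a smooth function $\varphi_R$ on $H^{-1}(B)$ with*
$$\omega_R=\omega_R^{\rm ov}+i\partial\bar\partial\varphi_R,\qquad \sup_{H^{-1}(B)}|\nabla^l\varphi_R|\le C_le^{-cR}\quad(l\ge0).$$
*Norms and covariant derivatives are those of $\omega_R^{\rm ov}$.*

**(c)** *At every point of $\mathcal M^*$, on a disc of fixed size around the image of the $j$-th node, $h_R$ agrees up to a factor $1+O(e^{-cR})$ with the direct sum of flat line bundle metrics and the rescaled metric of one of Tulli's wild harmonic bundles. The parameters of that bundle, as defined in §5, are $M_j$ and $x_j^*+O(e^{-cR})$.*

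Part (c) says that Tulli's correspondence is the mechanism behind (b): the Gibbons–Hawking coordinates are the parameters of the wild harmonic bundles that form at the nodes.

**Corollary 2.** *If $k\ge1$, there is a point of $H^{-1}(a^0)$ around which $(\log R)\,\omega_R$ converges smoothly, in rescaled holomorphic coordinates, to the product of $k$ Taub–NUT spaces and flat $\mathbb C^{2(G-k)}$. Along the corresponding ray $(E,R\Phi)$, the norm of the curvature of the Hitchin metric is asymptotic to a positive multiple of $\log R$.*

The $\mathrm{SL}_n$ moduli space is a complex submanifold of $\mathcal M$ carrying the induced metric, so (b) applies to it by restriction. We do not treat reducible curves or worse singularities, and we do not determine the best $c$.

The proof compares a single function on the two sides, the energy $R^2\|\Phi\|^2$. Integrating in $R$ turns this comparison into a bound on Kähler potentials. Savin's theorem then gives all derivatives, as in Y. Li's work on the SYZ conjecture [Li].

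Below, $C$ and $c$ denote positive constants independent of $R$ and of the point of $\mathcal M^*$. We write $\varepsilon=e^{-cR}$, and allow ourselves to decrease $c$ finitely many times.

## 2. Results used

**(Q1) Scaling** [Hi]. Put $\mu_R=R^2\|\Phi\|^2_{h_R}$. This is the moment map of $\Phi\mapsto e^{i\theta}\Phi$, and the holomorphic symplectic form has weight one under scaling. Hence
$$R\partial_R\omega_R=2i\partial\bar\partial\mu_R,\qquad \omega_R^{2G}=R^{2G}\omega_1^{2G}.$$
Over the locus of integral spectral curves, $H$ is proper with $G$-dimensional fibres.

**(Q2) Semiflat limit** [M2, Thm 1.1]. On each compact subset of $\mathcal M^*$, the difference $\omega_R-\omega_R^{\rm sf}$ tends to zero uniformly and exponentially fast as $R\to\infty$.

In [M2], the semiflat metric is the $L^2$ metric on $H^0(K_\Sigma)\oplus H^1(\mathcal O_\Sigma)$, using the Gauss–Manin splitting of the tangent space. In our coordinates this is $2R^2|da|_Y^2+2\pi^2|d\xi-(d\tau)Y^{-1}s|^2_{Y^{-1}}$, which is the complex Hessian of $\psi_R^{\rm sf}$.

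**(Q3) Decoupling** [M1, §2]. Consider a rank $n$ harmonic bundle on the unit disc, with Chern connection $D$ and eigenvalues $R\lambda_i\,dz$. Suppose $|\lambda_i|\le A$ and $|\lambda_i-\lambda_l|\ge A^{-1}$ for $i\ne l$. For large $R$, each eigenprojection $P$ satisfies
$$|P-P^*|+|DP|\le Ce^{-cR}$$
on the half disc. All constants depend only on $n$ and $A$.

**(Q4) Maximum principle** [Si, Lemma 3.1]. For two harmonic metrics $h,h'$ on the same Higgs bundle, $\operatorname{tr}(h^{-1}h')+\operatorname{tr}(h'^{-1}h)$ is subharmonic. So if $h=(1+O(\varepsilon))h'$ on the boundary of a disc, the same holds inside.

**(Q5) Normal form** [HM, Prop. 3.1]. A holomorphic deformation of a quadratic differential with a simple, respectively double, zero is locally $z\,dz^2$, respectively $(z^2+m)\,dz^2$. The coordinate $z$ and the number $m$ depend holomorphically on the parameters.

**(Q6) Small perturbations** ([Sa] with Schauder estimates; see [Li, §2.5]). Fix $l$. Let $\psi$ be smooth on the unit ball and sufficiently close to $|z|^2$ in $C^{l+4}$. Let $\psi+\varphi$ be smooth and plurisubharmonic, with the same complex Hessian determinant as $\psi$. If $\sup|\varphi|$ is sufficiently small, then $\|\varphi\|_{C^l}\le C\sup|\varphi|$ on the half ball. The constants depend only on $l$ and the dimension.

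**(Q7) Tulli's theorem** [Tu, §4.2]. Consider a rank two wild harmonic bundle on $\mathbb C$ with traceless Higgs field $\theta$ and $\det\theta=-(z^2+M)dz^2$, where $M>0$. Let $e^{i\vartheta}$ be the limiting holonomy of $D$, around large counterclockwise circles, on the eigenline with eigenvalue asymptotic to $z\,dz$. For $\zeta>0$, let $\sigma_\pm$ be flat sections of $D+\zeta^{-1}\theta+\zeta\theta^*$ with
$$|\sigma_\pm(z)|\exp\Big((\zeta+\zeta^{-1})\Big|\int_0^z\sqrt{z'^2+M}\,dz'\Big|\Big)\to1\qquad(z\to\pm\infty,\ z\in\mathbb R).$$
Then
$$\log|\sigma_+\wedge\sigma_-|=-\frac1{2\pi}\operatorname{Im}\int_0^\infty\frac{t-i\zeta}{t+i\zeta}\,\log\big(1-e^{i\vartheta-\pi M(t+1/t)}\big)\frac{dt}t.\tag{3}$$

This is the modulus of Tulli's identity $\mathcal X_m=\mathcal X_m^{\rm sf}\mathcal X_m^{\rm inst}$, with $m=M/2$ and $2\pi m^{(3)}=\vartheta$. To see this, note that $|\mathcal X_m|=|s_1\wedge s_3|$ in his notation, where $s_1,s_3$ are normalized using $z^2/2+m\log|z|$ in place of the integral. Since
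$$\Big|\int_0^z\sqrt{z'^2+2m}\,dz'\Big|=\frac{z^2}2+m\log|z|-\frac m2\log\frac m{2e}+o(1),$$
the change of normalization removes exactly the factor $|\mathcal X_m^{\rm sf}|=\exp\big(-(\zeta+\zeta^{-1})m\log\frac m{2e}\big)$. The right side of (3) is $\log\mathcal X_m^{\rm inst}$, with its two contours parametrized by $\pm it$.

## 3. Geometry of the model

For $(b,t)\in\mathbb C\times\mathbb R$, put
$$r=\sqrt{|b|^2+t^2},\qquad F_0(b,t)=t\operatorname{arsinh}(t/|b|)-r.$$
Then $\partial_tF_0=\operatorname{arsinh}(t/|b|)$, $\partial_t^2F_0=1/r$ and $|b|\partial_{|b|}F_0=-r$.

**Lemma 3.** *There is a real analytic function $S$ on $\mathbb C\times(-1,1)$ such that*
$$f(|b|,\tfrac12+t)=2\pi F_0+\big(2\pi t^2-\pi|b|^2+\tfrac\pi3\big)\log|b|+S(b,t).\tag{4}$$
*Moreover, $Mf_M(M,x)$ is bounded and is Lipschitz in $x$, uniformly in $M>0$.*

*Proof.* Let $\delta_0$ be the Dirac measure in $b$, and $\Delta$ the Laplacian of $\mathbb R^3$. We have
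$$\Delta\big[\cos(2\pi lt)K_0(2\pi l|b|)\big]=-2\pi\cos(2\pi lt)\,\delta_0 .$$
The series for $f$ converges in $L^1_{\rm loc}$, so $\Delta f=4\pi^2(t^2-|t|+\frac16)\delta_0$ for $|t|<1$. Also $\Delta F_0=-2\pi|t|\delta_0$, and the logarithmic term in (4) has Laplacian $4\pi^2(t^2+\frac16)\delta_0-4\pi$. Thus $\Delta S=4\pi$ as distributions, and $S$ is analytic.

The last assertion follows from (4) and periodicity when $M\le1$, and from the series when $M\ge1$. ∎

Put $t_j=x_j-\frac12$. By (1) and (4), for $|t_j|<1$,
$$F=\sum_j\Big(2\pi F_0(b_j,t_j)-\big(2\pi t_j+\tfrac\pi6\big)\log|a_j|\Big)+T,\tag{5}$$
where
$$T=4\pi^2x\cdot Y^\circ x-R^2\mathcal K^\circ+\sum_j\Big(\big(2\pi t_j^2-\pi|b_j|^2+\tfrac\pi3\big)\log\tfrac R\pi+S(b_j,t_j)\Big).\tag{6}$$
The function $T$ is smooth across $a_j=0$.

All derivatives of $f$ are bounded on $|b|\ge1$, so (4) controls $S$ there. Consequently, for $a\in B$, $|t_j|\le\frac34$ and bounded $x$,
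$$|T_x|\le C\log R,\qquad |\partial^lT|\le R^{C_l}.\tag{7}$$

**Lemma 4.** *For $B$ small and $R$ large, $T_{xx}\ge c$ when all $|t_j|\le\frac34$, and $F_{xx}\ge c$ everywhere. The forms $\omega_R^{\rm ov}$ and $\omega_R^{\rm sf}$ are Kähler on $\mathcal M^*$, and both have determinant $(4\pi^2R^2)^G$ in the coordinates $(a,\xi)$.*

*Proof.* We have
$$T_{xx}=8\pi^2Y^\circ+\operatorname{diag}\big(4\pi\log(R/\pi)+S_{tt}(b_j,t_j)\big).$$
The $j$-th added entry is $4\pi\log R+O(1)$ if $|b_j|\le1$. By (4), it is $-4\pi\log|a_j|+O(1)$ if $|b_j|\ge1$. So these entries can be made as large as we wish. The complementary block of $Y^\circ$ is positive definite, and therefore $T_{xx}\ge c$. Since $F_{xx}=T_{xx}+\operatorname{diag}(2\pi/r_j)$ and $F_{xx}$ is periodic in $x$, also $F_{xx}\ge c$.

Differentiating (2) gives $\psi_s=8\pi^2x^*$ and $\psi_a=-F_a$. Hence the $\xi\bar\xi$ block of the complex Hessian is $16\pi^4F_{xx}^{-1}=2\pi^2V^{-1}$, and its Schur complement is $-F_{a\bar a}$. The latter equals $2R^2V$, because $Y$ is pluriharmonic, $\mathcal K_{a\bar a}=2Y$, and $f$ is harmonic for $b\neq0$. This gives positivity and the determinant. The semiflat case is the same computation with $V=Y$. ∎

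To reach the singular fibres, put $v_j=e^{2\pi i\xi_j}$ and $u_j=a_j/v_j$. Let $\widetilde{\mathcal M}\subset\mathbb C^{2G}$ be the open set with coordinates $(u_j,v_j)_{j\le k}$ and $(a_i,\xi_i)_{i>k}$, defined by $a\in B$. Let $\mathcal D=\{\prod u_jv_j=0\}$. There is a natural surjective local biholomorphism, independent of $R$,
$$\Psi:\widetilde{\mathcal M}\setminus\mathcal D\to\mathcal M^*.$$

**Lemma 5.** *Fix $B'\Subset B$ and $l$. Let $o\in\widetilde{\mathcal M}\setminus\mathcal D$ have $a\in B'$ and $x^*\in[0,1]^G$. On the Euclidean ball of radius $R^{-C}$ about $o$, the form $\Psi^*\omega_R^{\rm ov}$ extends as $i\partial\bar\partial\tilde\psi$ with $\tilde\psi$ smooth. The derivatives of $\tilde\psi$ up to order $l$, and the inverse of its complex Hessian, are bounded by $R^C$.*

By periodicity, every point of $\mathcal M^*$ over $B'$ is $\Psi(o)$ for such an $o$.

*Proof.* We have $s_j=-\frac1{2\pi}\log|v_j|$. So by (5), $\psi_R^{\rm ov}$ differs by a pluriharmonic function from
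$$\tilde\psi=\max_x\Big[2\pi\sum_j\big(t_j\log|u_j/v_j|-F_0(b_j,t_j)\big)+8\pi^2\sum_{i>k}x_is_i-T\Big].$$
Put $\eta_j=-T_{x_j}/2\pi$. The $j$-th critical point equation is $\operatorname{arsinh}(t_j/|b_j|)=\log|u_j/v_j|+\eta_j$. The full system can therefore be written as
$$t_j-\frac R{2\pi}\big(e^{\eta_j}|u_j|^2-e^{-\eta_j}|v_j|^2\big)=0,\qquad T_{x_i}-8\pi^2s_i=0\quad(i>k).\tag{8}$$
At a solution,
$$r_j=\frac R{2\pi}\big(e^{\eta_j}|u_j|^2+e^{-\eta_j}|v_j|^2\big),\qquad \tilde\psi=2\pi\sum_j(r_j-t_j\eta_j)+8\pi^2\sum_{i>k}x_is_i-T.\tag{9}$$
These expressions are smooth across $\mathcal D$.

At $o$ we have $r_j\le CR$ and $|\eta_j|\le C\log R$. Hence $|u_j|,|v_j|\le R^C$, and the $s_i$ with $i>k$ are bounded. By (7), all derivatives of (8) are polynomially bounded in $R$ near $(o,x^*)$.

The $x$-Jacobian of (8) has rows $\delta_{jl}+r_jT_{x_jx_l}/2\pi$ for $j\le k$, and rows $T_{x_ix_l}$ for $i>k$. Its determinant is a sum of principal minors of $T_{xx}$ with nonnegative coefficients. The minor with indices $>k$ has coefficient $1$. By Lemma 4, the determinant is at least $c$.

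The implicit function theorem now solves (8) on a ball of radius $R^{-C}$, with polynomial bounds on derivatives. Off $\mathcal D$, this solution is $x^*$, by strict convexity of $F$. So (9) extends $\tilde\psi$.

Finally, $da_j\wedge d\xi_j=du_j\wedge dv_j/2\pi i$. By Lemma 4, the complex Hessian of $\tilde\psi$ has determinant $\text{const}\cdot R^{2G}$. Together with the upper bound on its entries, this bounds its inverse. ∎

## 4. A holomorphic connection on the spectral line bundle

Fix a point of $\mathcal M^*$, with the metric $h=h_R$. Let $\mathfrak d\in H^0(\Sigma,p^*K_X^{n-1})$ be the section equal to $\prod_{l\ne i}(\lambda_i-\lambda_l)$ on the $i$-th sheet.

Away from the branch points, $N\otimes p^*K_X^{(n-1)/2}$ is the tautological eigenline of $p^*E$. A local frame $e$ of $N$ therefore gives an eigenvector
$$\hat e=e\otimes\mathfrak d^{1/2},$$
defined up to sign. Define a connection $\nabla^N$ on $N$ by $\widehat{\nabla^Ne}=PD\hat e$, where $P$ is the eigenprojection. Since $D\hat e=PD\hat e+(DP)\hat e$,
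$$d\log|\hat e|_h^2=2\operatorname{Re}(\nabla^Ne/e)+O(|DP|).\tag{10}$$

**Lemma 6.** *$\nabla^N$ extends to a holomorphic, hence flat, connection on all of $\Sigma$.*

*Proof.* In a holomorphic eigenframe, the matrix $A$ of $D$ has type $(1,0)$ and satisfies $\bar\partial A=-R^2[\Phi,\Phi^*]$. The right side has zero diagonal, because $\Phi$ is diagonal. So the diagonal entries of $A$ are holomorphic.

At a ramification point, choose coordinates with $z=y^2$. A frame $e'$ of $N\otimes p^*K_X^{(n-1)/2}$ gives a frame $(e_1,e_2)=(e',ye')$ of the corresponding rank two summand of $E$. The eigenvector corresponding to $e'$ is $\frac12(e_1+e_2/y)$, and $P$ sends $\alpha e_1+\alpha'e_2$ to $\alpha+\alpha'y$ times this eigenvector. Since $dz=2y\,dy$, the connection form of $PD$ in this eigenvector is $-dy/2y+O(1)\,dy$. The factor $\mathfrak d^{1/2}$ contributes $+dy/2y+O(1)\,dy$. So the singularity is removable. ∎

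## 5. Two invariants of Tulli's harmonic bundles

Let $q=z^2+M$ with $M>0$. The curve $y^2=q$ is $\mathbb C^*$, with coordinate $U=(z+y)/\sqrt M$. On $E=p_*\mathcal O$, with basis $(e_1,e_2)=(1,y)$, multiplication by $y\,dz$ is the Higgs field
$$\Theta\,dz,\qquad \Theta=\begin{pmatrix}0&q\\1&0\end{pmatrix}.$$
As in §4, put $\hat1=(2y)^{1/2}\cdot\frac12(e_1+e_2/y)$. The wedge product of its values on the two sheets is $e_1\wedge e_2$, up to a phase.

Fix $x\in\mathbb R$. Prescribing the growth $|\hat1|\asymp|U|^x$ at both ends defines a filtered Higgs bundle of degree zero. It is stable, because the curve is irreducible. By [BB] (see [Tu, §3.3]), it has a harmonic metric $h$ with this growth and with $|e_1\wedge e_2|=1$. We call this *Tulli's bundle with parameters $(M,x)$*. Put
$$\rho=\log|\hat1|_h^2,\qquad \mathcal E(M,x)=\int_{\mathbb C}\big(|\Theta|_h^2-2|q|\big)\,i\,dz\wedge d\bar z .$$

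**Proposition 7.** *The function $\rho-2x\log|U|$ tends to $\gamma$ as $U\to\infty$ and to $-\gamma$ as $U\to0$, where*
$$\gamma=\gamma(M,x)=\frac{f_x(M,x)}{4\pi}.$$
*Moreover,*
$$\mathcal E(M,x)=\frac\pi6-\frac M2f_M(M,x).$$

For $x=0$, the energy formula appears in the physics literature [AM]. Computing the energy from a bilinear relation is an idea used in [AGM].

*Proof.* **Step 1: the ends.** Apply (Q3) on discs of radius $|z|/4$. It shows that $P-P^*$ and $DP$ are $O(e^{-c|z|^2})$ at infinity.

By the proof of Lemma 6, the form $\nabla^N1/1-x\,dU/U$ is holomorphic on $\mathbb C^*$. By (10) and the growth condition, its real part has zero period and a bounded primitive. A bounded harmonic function on $\mathbb C^*$ is constant, so the form vanishes.

By (10) again, $\rho-2x\log|U|$ has a limit at each end. The two limits sum to zero, because $|e_1\wedge e_2|=1$ and the eigenlines become orthogonal. Call them $\pm\gamma$. The $PD$-parallel eigenvector $U^{-x}\hat1$ has monodromy $-e^{-2\pi ix}$ around a large circle. So in (Q7) we have $\vartheta=\pi-2\pi x$.

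**Step 2: a closed form.** Let $(\mathbf v_+,\mathbf v_-)$ be a local $PD$-parallel eigenframe, with eigenvalues $\pm y$. In this frame, write
$$D=d+\begin{pmatrix}0&\alpha_+\\ \alpha_-&0\end{pmatrix}dz,\qquad \Theta^*=\begin{pmatrix}w&w_+\\ w_-&-w\end{pmatrix}.$$
Then $w=|\Theta|^2/2y$ and $\alpha_+\alpha_-=-\frac12\operatorname{tr}\big((D_zP)^2\big)$. Hence
$$\beta=\frac{\alpha_+\alpha_-}{2y}\,dz+(w-\bar y)\,d\bar z$$
is a well-defined form on the curve minus its two ramification points. It is odd under $y\mapsto-y$ and decays rapidly at both ends.

Hitchin's equations give $\partial_{\bar z}\alpha_\pm=\pm2yw_\pm$ and $\partial_zw=w_+\alpha_--\alpha_+w_-$. Therefore $d\beta=0$.

**Step 3: the Wronskian.** Work on the real $z$-axis with $y>0$, that is, on the ray $U>0$. Take $\mathbf v_+=U^{-x}\hat1$, so that $|\mathbf v_+|\to e^{\pm\gamma/2}$ as $z\to\pm\infty$. Write
$$\sigma_+=e^{-\gamma/2}\exp\Big(-(\zeta+\zeta^{-1})\int_0^zy+\zeta\int_z^\infty(w-y)\Big)(Z_+\mathbf v_++Z_-\mathbf v_-).$$
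This section is flat and correctly normalized if
$$Z_+(z)=1+\int_z^\infty(\alpha_++\zeta w_+)Z_-\,dz',$$
$$Z_-(z)=\int_z^\infty e^{-2\int_z^{z'}(y/\zeta+\zeta w)}(\alpha_-+\zeta w_-)Z_+\,dz'.$$
Here $y\ge\sqrt M$ and $w>0$, while $\alpha_\pm,w_\pm$ are continuous and rapidly decreasing. For small $\zeta$, iteration gives a solution with $Z_+=1+O(\zeta)$ and $Z_-=O(\zeta)$, uniformly on $\mathbb R$.

The second equation shows that $Z_-/\zeta\to\alpha_-/2y$ pointwise as $\zeta\to0$. By dominated convergence,
$$Z_+(-\infty)=1+\zeta\int_{\mathbb R}\frac{\alpha_+\alpha_-}{2y}\,dz+o(\zeta).$$

In the same way, $\sigma_-\sim\exp\big((\zeta+\zeta^{-1})\int_0^zy\big)\,\mathbf v_-/|\mathbf v_-|$ as $z\to-\infty$. Evaluating the constant $|\sigma_+\wedge\sigma_-|$ in that limit gives
$$\log|\sigma_+\wedge\sigma_-|=-\gamma+\zeta\operatorname{Re}\int_{U>0}\beta+o(\zeta).$$

Now expand (3), using $\frac{t-i\zeta}{t+i\zeta}=1-2i\zeta/t+O(\zeta^2/t^2)$ and
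$$\int_0^\infty e^{-\pi lM(t+1/t)}\,t^{-\nu-1}dt=2K_\nu(2\pi lM).$$
The right side of (3) becomes
$$\frac1\pi\sum_{l\ge1}\frac{\sin l\vartheta}{l}K_0(2\pi lM)-\frac{2\zeta}\pi\sum_{l\ge1}\frac{\cos l\vartheta}{l}K_1(2\pi lM)+O(\zeta^2)=-\frac{f_x}{4\pi}-\zeta\frac{f_M}{2\pi}+O(\zeta^2).$$
Thus $\gamma=f_x/4\pi$ and $\operatorname{Re}\int_{U>0}\beta=-f_M/2\pi$.

**Step 4: the energy.** By the definition of $\beta$, we have $\mathcal E=i\int_{\mathbb C^*}y\,dz\wedge\beta$. Cut $\mathbb C^*$ along $U>0$, and let $I$ be a primitive of $y\,dz$ on the cut surface. It increases by $\oint y\,dz=\pi iM$ from $\arg U=0$ to $\arg U=2\pi$. Stokes' theorem gives
$$\mathcal E=\pi M\int_{U>0}\beta-i\sum\lim\oint I\beta,$$
where the sum is over shrinking circles about the two ramification points.

Consider one of these points, lying over $z_0$. Oddness gives $\oint\beta=0$, so we may assume that $I$ vanishes there. Then $I=\frac23y\,(z-z_0)\,(1+O(z-z_0))$. From $P=\frac12(1+\Theta/y)$ and $\operatorname{tr}\Theta^2=2q$, we obtain
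$$\alpha_+\alpha_-=\frac1{16}\Big(\frac{q'}q\Big)^2-\frac{\operatorname{tr}\big((D_z\Theta)^2\big)}{8q}.$$
Hence $I\beta=\frac{dz}{48(z-z_0)}+O(1)|dz|$. The circle winds twice around $z_0$, so the limit is $\pi i/12$.

Therefore $\mathcal E=\pi M\int_{U>0}\beta+\pi/6$. Take real parts and apply Step 3. ∎

**The rescaled models.** Fix $\delta>0$, and let $m\in\mathbb C$ satisfy $0<|m|\le\delta^2/100$. Multiplying a Higgs field by a phase does not change its harmonic metrics. So, after rotating and dilating $z$, Tulli's bundle with $M=R|m|$ gives a harmonic metric for $R\Theta\,dz$ with $q=z^2+m$. Here $U=(z+y)/\sqrt m$, and we again normalize $|e_1\wedge e_2|=1$.

On $|z|\ge\delta/3$, (Q3) gives $|P-P^*|+|DP|\le Ce^{-cR|z|^2}$, **uniformly in $m$ and $x$**. Integrating (10) from infinity gives
$$\rho=2x\log|U|\pm\gamma(M,x)+O(\varepsilon)\qquad(|z|\ge\delta/3),\tag{11}$$
with the sign of $\log|U|$. Since $|\Theta|^2-2|q|=2|q|\,|P-P^*|^2$, we also have
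$$R^2\int_\Omega\big(|\Theta|^2-2|q|\big)\,i\,dz\wedge d\bar z=\mathcal E(M,x)+O(\varepsilon)\tag{12}$$
for every domain $\Omega$ containing $\{|z|\le\delta/3\}$.

For $q=z$, we use the standard fiducial solution (see [MSWW]). It is diagonal in $(e_1,e_2)$ and has determinant one. So $\rho$ is even in $y$, and (Q3) gives $\rho=O(\varepsilon)$ on $|z|\ge\delta/3$. By scaling, (12) holds with $\mathcal E(M,x)$ replaced by a universal constant.

## 6. The energy estimate

Define a function on $\mathcal M^*$ by
$$\mu_R^{\rm ov}=\tfrac12R\partial_R\psi_R^{\rm ov}=R^2\mathcal K-\tfrac12\sum_jM_jf_M(M_j,x_j^*).$$
The second equality holds because $x^*$ is a critical point in (2).

**Proposition 8.** *There is a constant $\mathcal E_0$ such that $\mu_R-\mu_R^{\rm ov}=\mathcal E_0+O(\varepsilon)$, uniformly on $\mathcal M^*$. Theorem 1(c) also holds.*

No lower bound on the $|a_j|$ is assumed. The use of the maximum principle in Step 2 is in the spirit of [MS].

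*Proof.* **Step 1: decomposing the curve.** By (N) and (Q5), near each critical value of $\Sigma_0\to X$ the two colliding eigenvalues are $(\lambda_0(z)\pm y)\,dz$. Here $\lambda_0$ is holomorphic, and $y^2=z$ or $y^2=z^2+m_j$. All other eigenvalues stay separated. Fix a small $\delta$ such that the coordinate discs $|z|<3\delta$ are disjoint. Then shrink $B$ so that $|m_j|\le\delta^2/100$.

At a simple branch point, let $\Omega=\{|z|\le\delta\}$. At the $j$-th node, put $L_j=\log(2\delta/|m_j|^{1/2})$ and define the *neck* by
$$-L_j\le\log|U|\le L_j .$$
It is the double cover of a filled ellipse $\Omega$ close to $\{|z|\le\delta\}$.

Take $A_j$ to be the counterclockwise circle $\log|U|=L_j$. Then $a_j=\pi im_j$, so $M_j=R|m_j|$. The cycle $B_j$ crosses the neck from $\log|U|=L_j$ to $\log|U|=-L_j$. By (1),
$$Y-\operatorname{diag}(L_j/\pi)=O(1).\tag{13}$$

Let $\Sigma^\circ$ be the part of $\Sigma$ lying over the complement of the interiors of all the discs $\Omega$. Use the branch $0\le\arg a_j<2\pi$. Then $\operatorname{Re}\tau$ is bounded, and $\arg U$ varies by a bounded amount along each neck crossing. Apart from these crossings, all the cycles can be taken in $\Sigma^\circ$, with uniformly bounded length.

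By (Q3), outside the discs $|z|<\delta/3$,
$$|P-P^*|+|DP|=O(\varepsilon).\tag{14}$$

Write the holonomies of $\nabla^N$ along $A_i$ and $B_i$ as $e^{-2\pi i\hat x_i}$ and $e^{2\pi i\chi_i}$. Subtracting from $\nabla^N$ the holomorphic form with $A$-periods $2\pi i\hat x$ makes the $A$-holonomy trivial. So we may take
$$\xi=\chi+\tau\hat x.\tag{15}$$
By (10) and (14),
$$\operatorname{Im}\hat x_i=O(\varepsilon)\quad\text{for all }i,\qquad \operatorname{Im}\chi_i=O(\varepsilon)\quad\text{for }i>k.\tag{16}$$

**Step 2: matching with the models.** Fix one of the discs $\Omega$. On each component of $p^{-1}(\Omega)$ that is a disc, choose a $\nabla^N$-parallel frame $e$. By (10) and (14), we can scale it so that $\log|\hat e|^2=O(\varepsilon)$ on the boundary.

On the $j$-th neck, choose a frame with $\nabla^Ne=\hat x_j\,(dU/U)\,e$. By (10), (14) and (16), the function $\log|\hat e|^2$ is constant up to $O(\varepsilon)$ on each boundary circle. Scale $e$ so that
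$$\log|\hat e|^2=\pm\kappa_j+O(\varepsilon)\qquad\text{on }\log|U|=\pm L_j,$$
for some $\kappa_j\in\mathbb R$. The function $\gamma$ is continuous and periodic in $x$. So there is $x_j\in\mathbb R$ with
$$2x_jL_j+\gamma(M_j,x_j)=\kappa_j.\tag{17}$$

On the two-sheeted component, write $\mathfrak d=2y\,\nu^2$, where $\nu$ is a frame of $p^*K_X^{(n-1)/2}$. The square root exists because, for small $\delta$, the quotient $\mathfrak d/2y$ extends to a nonvanishing function on a polydisc in $(z,y)$.

The frame $e\nu$ identifies the rank two summand of $(E,\Phi-\lambda_0dz)$ over $\Omega$ with the model bundle of §5, and sends $\hat e$ to $\hat1$. Give this summand the model metric, with parameter $x_j$ in the case of a node. Give each remaining line summand the flat metric $|\hat e|=1$. The direct sum $h'$ is a harmonic metric for $(E,R\Phi)|_\Omega$.

On $\partial\Omega$, the eigenvectors $\hat e$ are orthogonal up to $O(\varepsilon)$ for both $h_R$ and $h'$. Their lengths in the two metrics agree up to a factor $1+O(\varepsilon)$, by (11), (17) and our normalizations. By (Q4),
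$$h_R=(1+O(\varepsilon))\,h'\qquad\text{on }\Omega.\tag{18}$$

On the collar $L_j-\log2\le\log|U|\le L_j$, equation (10) gives
$$\log|\hat e|^2_{h_R}=2\operatorname{Re}\hat x_j\,\log|U|+\text{const}+O(\varepsilon).$$
Comparing with (11) and (18), we get $\operatorname{Re}\hat x_j=x_j+O(\varepsilon)$. For $i>k$, define $x_i=\operatorname{Re}\hat x_i$. Then
$$\hat x=x+O(\varepsilon).\tag{19}$$

**Step 3: identifying $x$.** Follow the parallel section $U^{-\hat x_j}e$ across the neck along $B_j$. The logarithm of its squared norm changes by $-2\kappa_j+4L_j\operatorname{Re}\hat x_j+O(\varepsilon)$. Along the rest of $B_j$, it changes by $O(\varepsilon)$. The total change is $-4\pi\operatorname{Im}\chi_j$. By (17),
$$\operatorname{Im}\chi_j=\frac{\gamma(M_j,x_j)}{2\pi}-\frac{L_j}\pi(\operatorname{Re}\hat x_j-x_j)+O(\varepsilon).$$

Let $\boldsymbol\gamma$ be the vector with entries $\gamma(M_j,x_j)$, padded with zeros. Taking imaginary parts in (15) and using (16), we find
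$$s=Yx+\frac{\boldsymbol\gamma}{2\pi}+\big(Y-\operatorname{diag}(L_j/\pi)\big)(\operatorname{Re}\hat x-x)+O(\varepsilon).$$
The lengths $L_j$ can be arbitrarily large, but they occur only in the bounded combination (13). By (19), the third term is $O(\varepsilon)$.

Since $\gamma=f_x/4\pi$, we have shown that
$$8\pi^2s=F_x(a,x)+O(\varepsilon).$$
The point $x^*$ solves this equation exactly, and $F_{xx}\ge c$. Hence $x=x^*+O(\varepsilon)$. With (18), this proves Theorem 1(c).

**Step 4: the energy.** The difference $\mu_R-R^2\mathcal K$ is the integral over $X$ of $R^2\big(|\Phi|^2_{h_R}-\sum_i|\lambda_i|^2\big)$. By (14), the complement of the discs contributes $O(R^2\varepsilon)$.

On each disc $\Omega$ we have $R^2\int_\Omega|\Phi|^2_{h'}=O(R^2)$, by (12) and the boundedness of $\mathcal E$. So by (18), replacing $h_R$ by $h'$ costs $O(R^2\varepsilon)$. For $h'$, the integrand is $R^2(|\Theta|^2-2|q|)$.

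Now apply (12) and Proposition 7, and absorb powers of $R$ into $\varepsilon$. This gives
$$\mu_R=R^2\mathcal K+\mathcal E_0-\tfrac12\sum_jM_jf_M(M_j,x_j)+O(\varepsilon),$$
where $\mathcal E_0$ depends only on the numbers of nodes and simple branch points. By Lemma 3 and Step 3, we may replace $x_j$ by $x_j^*$. ∎

## 7. Proof of Theorem 1

It remains to prove (a) and (b).

**Step 1: the potential.** On $\mathcal M^*$, define
$$\varphi_R=-2\int_R^\infty\big(\mu_{R'}-\mu_{R'}^{\rm ov}-\mathcal E_0\big)\frac{dR'}{R'}.$$
By Proposition 8, the integral converges uniformly and $\sup_{\mathcal M^*}|\varphi_R|=O(\varepsilon)$. By (Q1) and the definition of $\mu_R^{\rm ov}$,
$$R\partial_R(\omega_R-\omega_R^{\rm ov})=2i\partial\bar\partial(\mu_R-\mu_R^{\rm ov}-\mathcal E_0).$$

We have $|\psi_R^{\rm ov}-\psi_R^{\rm sf}|\le\sum_j\sup_x|f(M_j,x)|$, and this tends to zero locally uniformly on $\mathcal M^*$. With (Q2), it follows that $\omega_R-\omega_R^{\rm ov}\to0$ as currents. Integrating from $R$ to $\infty$ gives
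$$\omega_R=\omega_R^{\rm ov}+i\partial\bar\partial\varphi_R\qquad\text{on }\mathcal M^*.$$
By elliptic regularity, $\varphi_R$ is smooth there.

By (Q1) and Lemma 4, the ratio $\omega_R^{2G}/(\omega_R^{\rm sf})^{2G}$ is independent of $R$. By (Q2), it equals $1$. Lemma 4 then gives
$$\omega_R^{2G}=(\omega_R^{\rm ov})^{2G}.\tag{20}$$

**Step 2: extension across the singular fibres.** Fix $R$ and a ball $\mathbb B$ from Lemma 5. On $\mathbb B\setminus\mathcal D$ we have
$$\Psi^*\omega_R=i\partial\bar\partial W,\qquad W=\tilde\psi+\varphi_R\circ\Psi .$$
The function $W$ is bounded and plurisubharmonic, so it extends as such to $\mathbb B$.

By the Chern–Levine–Nirenberg inequality, the graph of $\Psi$ has locally finite volume in $\mathbb B\times\mathcal M$. Bishop's theorem [Bi] says that a pure-dimensional analytic set, defined off an analytic subset and of locally finite volume near it, has analytic closure. So the closure of the graph is analytic. It is proper over $\mathbb B$, because $H$ is proper and $H\circ\Psi$ extends to $\mathbb B$.

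Let $\Gamma$ be a resolution of this closure, with projections $p_1$ to $\mathbb B$ and $p_2$ to $\mathcal M$. The map $p_1$ is a proper modification, so its fibres are compact and connected.

Off $p_1^{-1}(\mathcal D)$, the function $W\circ p_1$ differs locally from a smooth potential of $p_2^*\omega_R$ by a bounded pluriharmonic function. Such functions extend across analytic sets. So $W\circ p_1$ extends to a smooth global potential for $p_2^*\omega_R$. Being plurisubharmonic, it is constant on each fibre of $p_1$. Thus $p_2^*\omega_R$ vanishes along these fibres, and $p_2$ is constant on them.

It follows that $\Psi$ extends holomorphically to $\mathbb B$. By the same removability argument, $\varphi_R\circ\Psi$ extends smoothly. By (20) and Lemma 5, the extended map $\Psi$ is a local biholomorphism.

Every point of $H^{-1}(B')$ lies in the image of such a ball. Indeed, it is a limit of points $\Psi(o_\nu)$, with $o_\nu$ as in Lemma 5 and $\operatorname{Re}\xi_i\in[0,1]$ for $i>k$. For fixed $R$, the $o_\nu$ are bounded and the balls have a common radius. So a subsequential limit of the $o_\nu$ lies in one of the balls, and it maps to the given point.

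Hence $\omega_R^{\rm ov}$ extends to a smooth Kähler form on $H^{-1}(B')$, and $\varphi_R$ extends smoothly. This proves (a).

**Step 3: derivatives.** Fix $l$, and let $o$ be as in Lemma 5. Subtract from $\tilde\psi$ the pluriharmonic part of its second-order Taylor polynomial at $o$. Make a linear change of coordinates so that its complex Hessian at $o$ is the identity. This change and its inverse are polynomially bounded in $R$.

Next, dilate a ball of radius $R^{-C'}$ to unit size, and multiply both potentials by $R^{2C'}$. If $C'=C'(l)$ is large, Lemma 5 makes the rescaled $\tilde\psi$ as close to $|z|^2$ in $C^{l+4}$ as we wish. The rescaled $\varphi_R$ is $O(R^{2C'}e^{-cR})$.

By (20), (Q6) applies once $R$ is large. Scaling back, we obtain
$$|\nabla^l\varphi_R|\le R^{C_l}e^{-cR}\qquad\text{at }\Psi(o),$$
uniformly in $o$.

The threshold for $R$ can be taken independent of $l$. Once the case $l=3$ is known, (20) is a uniformly elliptic equation on the rescaled balls, and Schauder estimates give the higher derivatives with further polynomial losses.

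By continuity, the bounds hold on all of $H^{-1}(B')$. Halving $c$ absorbs the polynomial factors. Renaming $B'$ as $B$ proves (b). ∎

## 8. Proof of Corollary 2

Let $x^0=(\frac12,\dots,\frac12)$. Choose $o\in\widetilde{\mathcal M}$ with $u=v=0$, $a=a^0$, and $\xi_i=\xi_i^0$ for $i>k$, where $\operatorname{Im}\xi_i^0=(Y^\circ(a^0)x^0)_i$. Then $x^0$ solves (8) at $o$ for every $R$. By (6), the numbers $\eta_j^0=\eta_j(a^0,x^0)$ do not depend on $R$.

Put $\Lambda=\log R$, and rescale by
$$u_j=\frac{e^{-\eta_j^0/2}u_j'}{\sqrt{R\Lambda}},\qquad v_j=\frac{e^{\eta_j^0/2}v_j'}{\sqrt{R\Lambda}},\qquad t_j=\frac{t_j'}\Lambda .$$
For $i>k$, rescale by
$$a_i=a_i^0+\frac{a_i'}{R\sqrt\Lambda},\qquad \xi_i=\xi_i^0+\frac{\xi_i'}{\sqrt\Lambda},\qquad x_i=x_i^0+\frac{x_i'}{\sqrt\Lambda}.$$

Let $Y'$ be the block of $Y^\circ(a^0)$ with indices $>k$. Remove from $T$ its linear Taylor term in $x$ at $(a^0,x^0)$, and a suitable pluriharmonic function of $a$. By (6), $\Lambda$ times the remainder converges, smoothly on compact sets, to
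$$\sum_j\Big(2\pi t_j'^2-\frac{|u_j'v_j'|^2}\pi\Big)+4\pi^2x'\cdot Y'x'-2\,a'\cdot Y'\bar a' .$$

The rescaled equations (8) therefore converge to
$$2\pi t_j'=e^{-2t_j'}|u_j'|^2-e^{2t_j'}|v_j'|^2,\qquad Y'x'=\operatorname{Im}\xi'.$$
This system has a unique solution, and it is nondegenerate. So the rescaled solutions of (8) converge smoothly. In particular $x^*\to x^0$, so for large $R$ the extended map $\Psi$ of §7 is defined on any given compact set in the primed coordinates.

Put $P_j=e^{-2t_j'}|u_j'|^2$ and $Q_j=e^{2t_j'}|v_j'|^2$. By (9), modulo pluriharmonic functions, $\Lambda\tilde\psi$ converges smoothly to
$$\sum_j\Big(P_j+Q_j+\frac{P_j^2+Q_j^2}{2\pi}\Big)+2\,a'\cdot Y'\bar a'+4\pi^2\operatorname{Im}\xi'\cdot Y'^{-1}\operatorname{Im}\xi',$$
where $|u_j'|^2=e^{(P_j-Q_j)/\pi}P_j$ and $|v_j'|^2=e^{(Q_j-P_j)/\pi}Q_j$.

Each term of the sum over $j$ is LeBrun's potential for the Taub–NUT metric [Le]. The remaining terms give a flat metric. By Theorem 1(b), $\Lambda\omega_R$ has the same limit around $\Psi(o)$. The curvature of Taub–NUT is nonzero at its centre, which gives the curvature statement. ∎
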